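\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\mirror}[1]{\overleftarrow{#1}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sg}{\mathsf{g}}
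\newcommand{\eps}{\varepsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{The divisor problem for an integer and its reverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mirror{n}$ be the integer obtained by reading the base~$b$ digits of $n$ backwards. For every sufficiently large base $b$ we prove that
$$
\sum_{b^{N-1}\le n<b^N}\tau(n)\tau(\mirror{n})
=b^N\Pi_b(\log b^N)+O\bigl(b^N\exp(-c\sqrt N)\bigr),
$$
where $\tau$ is the divisor function and $\Pi_b$ is a quadratic polynomial. We obtain a power saving in the corresponding sum of Fourier coefficients of cusp forms. We also show that the pair $(n,\mirror{n})$ has level of distribution $1-\eps$ when $b$ is large in terms of $\eps$. The divisors close to the square root are handled by effective equidistribution of pairs of horocycles.
\end{abstract}

\keywords{divisor function, digital reverse, cusp forms, horocycle flow}
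\subjclass[2020]{11A63, 11N37, 11F30, 37A17}

\maketitle
\tableofcontents

\section*{Notations}

The constants implied by $O$ and $\ll$ may depend on the base $b$, on $\eps$ and on the cusp forms under consideration. In Sections~\ref{sec:horo} and~\ref{sec:large} they are absolute. The letter $C$ stands for an absolute positive constant, and $c$ for a positive constant that may depend on $b$ and $\eps$. Both may change from line to line.

We put $\e(t)=\exp(2\pi it)$ and write $\|t\|$ for the distance from $t$ to $\Z$. For a matrix, $\|\cdot\|$ is the operator norm. The relation $q\sim Q$ means $Q\le q<2Q$, and $d\mid b^\infty$ means that $d$ divides a power of $b$.

Euler's function is $\varphi$ and Euler's constant is $\gamma_0$. A star restricts a sum to reduced residues, and $c_q(n)=\sum^*_{h\bmod q}\e(hn/q)$ is the Ramanujan sum. Finally, $\cQ(H)$ is the set of elements of $\Q/\Z$ with denominator at most $H$.

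\section{Introduction}

\subsection{Motivation and set-up}

Fix a base $b\ge2$. For $0\le n<b^L$ with digits $d_0,\dots,d_{L-1}$ we write
$$
n=\sum_{j=0}^{L-1}d_jb^j,\qquad R_L(n)=\sum_{j=0}^{L-1}d_jb^{L-1-j}.
$$
If $n$ has exactly $N$ digits, its \emph{reverse} is $\mirror{n}=R_N(n)$. We always put $x=b^N$. The two integers are tied by the congruence
\begin{equation}\label{eq:congr}
\mirror{n}\equiv b^{N-1}n \pmod{b^2-1},
\end{equation}
but away from the primes dividing $b^3-b$ their factorisations are expected to be independent.

This expectation has been tested in several ways. In base~$2$, Dartyge, Martin, Rivat, Shparlinski and Swaenepoel~\cite{DMRSS} counted the $n$ for which $n$ and $\mirror n$ are both squarefree. They also sifted the products $n\mirror n$, for which they obtained the level of distribution $x^{1/2-\eps}$. Bhowmik and Suzuki~\cite{BS1,BS2} and Dartyge, Rivat and Swaenepoel~\cite{DRS} studied the reverses of primes in arithmetic progressions, and the latter authors found infinitely many primes with an almost prime reverse. Harm and Johnston~\cite{HJ} gave additive applications. For the related case of palindromes we refer to~\cite{Col,JK,Tux,TP}.

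In these distribution results, one of $n$ and $\mirror n$ is subject only to congruences of moderate modulus, or to a condition that such congruences approximate. For the pair $(n,n+1)$, the classical question beyond this range is the additive divisor problem, solved by Ingham~\cite{Ing} and Estermann~\cite{Est}. We study its counterpart
$$
S(N)=\sum_{b^{N-1}\le n<b^N}\tau(n)\tau(\mirror n).
$$
To our knowledge, no asymptotic formula for $S(N)$ has been proved in any base.

There are two difficulties. First, the hyperbola method leads to two moduli of size up to $\sqrt x$, whose product is as large as the number of terms. Second, the analogous independence statement for polynomials over a finite field is false, since reversing the coefficients respects multiplication. A proof must therefore use the carries.

\subsection{Main results}

\subsubsection{The divisor function}

We solve the problem in all but finitely many bases.

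\begin{theorem}\label{thm:tau}
There is an absolute constant $b_0$ such that, for every $b\ge b_0$ and $N\ge1$,
$$
S(N)=x\,\Pi_b(\log x)+O\bigl(x\exp(-c\sqrt N)\bigr).
$$
Here $\Pi_b$ is a polynomial of degree $2$, depending only on $b$, with leading coefficient
$$
\biggl(1-\frac1b\sum_{k\mid b}\frac{\varphi(k)}k\biggr)\sum_{q\mid b^2-1}\frac{\varphi(q)}{q^2}>0 .
$$
\end{theorem}

The whole polynomial is the sum of the terms~\eqref{eq:Pi} below. The constant $b_0$ depends on the exponents in a theorem of Lindenstrauss, Mohammadi and Wang~\cite{LMW}, and we have not computed it. Our method does not reach small bases such as $2$ or $10$.

\subsubsection{Cusp forms}

For cusp forms there is no main term and we save a power of $x$.

\begin{theorem}\label{thm:cusp}
For $i=1,2$, let $\sum_{n\ge1}\lambda_i(n)n^{(k_i-1)/2}\e(nz)$ be a holomorphic cusp form of weight $k_i$ for $\SL_2(\Z)$. There is $\delta>0$, depending only on $k_1$ and $k_2$, such that for every $b\ge b_0$ and $N\ge1$,
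$$
\sum_{b^{N-1}\le n<b^N}\lambda_1(n)\lambda_2(\mirror n)\ll x^{1-\delta}.
$$
\end{theorem}

\subsubsection{Arithmetic progressions}

We also obtain an estimate of Elliott--Halberstam type. The exponent $1$ in its range cannot be increased.

\begin{theorem}\label{thm:level}
Let $0<\eps\le1/4$ and let $b$ be sufficiently large in terms of $\eps$. Let $A(m_1,r_1;m_2,r_2)$ be the number of $0\le n<x$ with $n\equiv r_1 \pmod{m_1}$ and $R_N(n)\equiv r_2\pmod{m_2}$. Then
$$
\sum_{\substack{m_1m_2\le x^{1-\eps}\\ \gcd(m_1m_2,b^3-b)=1}}\max_{r_1,r_2}
\Bigl|A(m_1,r_1;m_2,r_2)-\frac{x}{m_1m_2}\Bigr|\ll x\exp(-c\sqrt N).
$$
\end{theorem}

\subsection{Our approach to estimate $S(N)$}\label{sec:approach}

We expand $\tau(n)$ and $\tau(\mirror n)$ in Ramanujan sums, with moduli $q,k\le2\sqrt x$. The small moduli produce the main term. The intermediate ones are controlled by
$$
F_L(\alpha,\beta)=b^{-L}\sum_{0\le n<b^L}\e\bigl(\alpha n+\beta R_L(n)\bigr)
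$$
through the next estimate, which we prove in Section~\ref{sec:F}.

\begin{lemma}\label{lem:medium}
Let $0<\eps\le 1/4$ and let $b$ be sufficiently large in terms of $\eps$. For $Q,K\ge1$ with $QK\le x^{1-\eps}$, and uniformly in $\xi,\xi'\in\R$,
$$
\sum_{q\sim Q}\sum_{k\sim K}\frac1{qk}\sums_{h\bmod q}\ \sums_{l\bmod k}
\Bigl|F_N\Bigl(\frac hq+\xi,\frac lk+\xi'\Bigr)\Bigr|\ll (QK)^{-c}.
$$
\end{lemma}

For a fixed base, the range $qk>x^{1-\eps}$ cannot be discarded by an upper bound, and we need cancellation between different moduli. We find it on the space $X=\SL_2(\R)/\SL_2(\Z)$ of unimodular lattices in $\R^2$. Let $\mu$ be its invariant probability measure, and put
$$
\su(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
\sa(T)=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\qquad
\Lambda(\alpha,T)=\sa(T)\su(\alpha)\Z^2 .
$$
Note that $\sa(T)\su(r)=\su(Tr)\sa(T)$.

The height $\hgt(\Lambda)$ is the larger of $1$ and the reciprocal of the length of a shortest nonzero vector of $\Lambda$. For a smooth function $\Psi$ on $X$ let
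$$
\cN(\Psi)=\max_D\ \sup_{\Lambda\in X}\ \hgt(\Lambda)^\ell\,|D\Psi(\Lambda)|.
$$
Here $D$ runs over the monomials of degree at most $\ell$ in a fixed basis of the Lie algebra, and $\ell\ge1$ is an absolute constant fixed in Section~\ref{sec:horo}. We use the same notation on $X^2$, where the height of a pair is the larger of the two heights.

\begin{defin}
A function $f:\{0,\dots,x-1\}\to\mathbb C$ is \emph{$Z$-automorphic} if there is a smooth function $\Psi_f$ on $X$ with $\cN(\Psi_f)\le Z$ and $\int\Psi_f\,d\mu=0$ such that
$$
\sum_{0\le n<x}f(n)\e(n\alpha)=\sqrt x\;\Psi_f\bigl(\Lambda(\alpha,x)\bigr)\qquad(\alpha\in\R).
$$
\end{defin}

Most of our work goes into the following statement, proved in Section~\ref{sec:proofcrit}.

\begin{lemma}\label{lem:critical}
There is an absolute constant $\eta>0$ with the following property. If $b$ is sufficiently large, $N$ is sufficiently large in terms of $b$, and $f,g$ are $x^\eta$-automorphic, then
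$$
\Bigl|\sum_{0\le n<x}f(n)g\bigl(R_N(n)\bigr)\Bigr|\le x^{1-\eta}.
$$
\end{lemma}

The proof is by contradiction. In a large base, a large correlation matches many frequencies of $g$ with frequencies of $f$, by an approximately additive rule. By Section~\ref{sec:horo}, a small amount of data at a frequency of $g$ nearly determines the lattice at the matching frequency of $f$. In Section~\ref{sec:large} we deduce that the rule sends many rational numbers of small denominator to numbers of the same kind. This is impossible, because additivity makes the rule commute with multiplication by $b$, whereas reversal turns multiplication by $b$ into division by $b$.

Our main external input is the theorem of~\cite{LMW}, an effective form of Ratner's rigidity for products of horocycle flows~\cite{Rat}. Forni, Kanigowski and Radziwi\l\l~\cite{FKR} used it to estimate bilinear sums along horocycles. Blomer and Michel~\cite{BM} studied pairs of horocycles matched by a modular multiplication, and their relation to convolution sums.

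\section{Study of $F_L(\alpha,\beta)$}\label{sec:F}

\subsection{Product formula}

Since $R_L$ is an involution, $F_L(\alpha,\beta)=F_L(\beta,\alpha)$. Summing digit by digit gives
\begin{equation}\label{eq:product}
|F_L(\alpha,\beta)|=\prod_{j=0}^{L-1}U(\theta_j),\qquad
\theta_j=\alpha b^j+\beta b^{L-1-j},\qquad
U(t)=\Bigl|\frac{\sin\pi bt}{b\sin\pi t}\Bigr|.
\end{equation}
For $|t|\le1/b$, Euler's product for the sine gives $U(t)=\prod_{m\ge1,\,b\nmid m}(1-b^2t^2/m^2)$. Hence
\begin{equation}\label{eq:U}
U(t)\le1-b^2\|t\|^2\quad\text{if }\|t\|\le\frac1b,\qquad U(t)\le\frac1{2b\|t\|}\quad\text{if }\|t\|>\frac1b.
\end{equation}
In particular $U(t)\le\exp(-\|t\|^2)$ for all $t$.

Either frequency can be eliminated from two consecutive factors:
\begin{equation}\label{eq:elim}
b\theta_{j+1}-\theta_j=(b^2-1)b^j\alpha,\qquad
b\theta_j-\theta_{j+1}=(b^2-1)b^{L-2-j}\beta .
\end{equation}
This device is due to Col~\cite{Col}, and was applied to $F_L$ in~\cite[Section~2.3]{DMRSS} and~\cite{DRS}.

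\subsection{An individual bound}

Let $\cD$ be the set of positive integers that divide $(b^2-1)b^j$ for some $j\ge0$. The next lemma is essentially contained in the papers just cited.

\begin{lemma}\label{lem:individual}
If $\gcd(h,q)=1$ and $q\notin\cD$, then for all integers $i\ge0$ and all $\beta\in\R$,
$$
|F_L(b^ih/q,\beta)|\ll\exp(-cL/\log 2q).
$$
\end{lemma}

\begin{proof}
Put $\alpha=b^ih/q$. Then $\|(b^2-1)b^j\alpha\|\ge1/q$ for every $j\ge0$. Since $\|bt\|=b\|t\|$ when $\|t\|\le1/(2b)$, any $\lceil\log_bq\rceil+1$ consecutive indices include one with $\|(b^2-1)b^j\alpha\|\ge1/(2b)$. For such $j\le L-2$, by~\eqref{eq:elim}, one of $\|\theta_j\|$ and $\|\theta_{j+1}\|$ is at least $1/(2b(b+1))$. We conclude by~\eqref{eq:product}.
\end{proof}

\subsection{Decomposition into cells}

Let $\T_M=b^{-M}\Z/\Z$, and divide $\R/\Z$ into the $b$ arcs $[m/b,(m+1)/b)$. Two points $(\alpha,\beta)$ of $\T_M^2$ lie in the same \emph{cell} if, for each $0\le j<M$, their values of $\alpha b^j+\beta b^{M-1-j}$ lie in the same arc. Part~(ii) below is a form of the familiar $L^1$ bound in large bases, see for instance~\cite{BS1,May}.

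\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(i)] Within a cell, each of $\alpha$ and $\beta$ determines the other.
\item[(ii)] The sum over all cells of the maximum of $|F_M|$ on the cell is at most $(3+\log b)^M$.
\item[(iii)] The difference $(w,v)$ of two points of a cell satisfies
\begin{equation}\label{eq:diff}
\|wb^j+vb^{M-1-j}\|<1/b\qquad(0\le j<M).
\end{equation}
For each $v$, at most $2^M$ elements $w\in\T_M$ satisfy~\eqref{eq:diff}.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\in\T_M$ we have $b^M\alpha=0$. Once $b^{j+1}\alpha$ is known, $b^j\alpha$ is one of $b$ equally spaced points. A half-open arc of length $1/b$ contains one of these points, and an open arc of length $2/b$ contains at most two. Descending induction on $j$, together with the symmetry between $\alpha$ and $\beta$, gives (i) and (iii).

By~\eqref{eq:U}, the suprema of $U$ on the $b$ arcs have sum at most $2+\sum_{m\le b/2}1/m\le3+\log b$. Now (ii) follows from~\eqref{eq:product}.
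\end{proof}

\subsection{A positive definite majorant}

\begin{lemma}\label{lem:majorant}
For $b\ge8$ there is an integer valued random variable $d$ with $|d|<b$ and $\mathbb P(d=0)\le C(\log b)/b$ such that $U^+(t)=\E\,\e(td)$ is real and $U^+(t)\ge U(t)$ for all $t$.
\end{lemma}

\begin{proof}
Let $H=\lfloor b/8\rfloor$. Choose $h$ uniformly in $\{1,\dots,H\}$, and let $d$ be the difference of two independent uniform elements of $\{0,\dots,h-1\}$. Then $\mathbb P(d=0)=H^{-1}\sum_{h\le H}1/h$, and $U^+(t)$ is the average over $h\le H$ of the nonnegative quantities
$$
\Bigl|\frac1h\sum_{0\le m<h}\e(mt)\Bigr|^2\ge1-4h^2\|t\|^2 .
$$
By~\eqref{eq:U}, this settles the case $\|t\|\le1/b$.

Let $\|t\|>1/b$. The terms with $h\le\max\{1,1/(4\|t\|)\}$ are at least $3/4$. If all terms are of this kind, then $U^+(t)\ge3/4\ge U(t)$. Otherwise there are at least $1/(8\|t\|)$ such terms, and $U^+(t)\ge3/(4b\|t\|)\ge U(t)$.
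\end{proof}

\subsection{Proof of Lemma~\ref{lem:medium}}

By symmetry we may assume that $K\le Q$. Put $Y=QK$, and let $L$ be the least positive integer with $b^{(1-\eps)L}\ge Y$. Then $L\le N$ and $b^{(1-\eps)L}\ll Y$. With $\alpha=h/q+\xi$ and $\beta=b^{N-L}(l/k+\xi')$, we have
$$
\Bigl|F_N\Bigl(\frac hq+\xi,\frac lk+\xi'\Bigr)\Bigr|\le|F_L(\alpha,\beta)|=\prod_{j<L}U(\theta_j).
$$
Call $j<L$ \emph{large} if $\|\theta_j\|>b^{-4}$, and put $\sigma=\eps/12$. We shall use that only $Y^{o(1)}$ integers below $2K$ divide $b^\infty$.

\smallskip
\emph{Terms with at least $\sigma L$ large indices.} Let $r=\lceil2/\eps\rceil$. Some residue class modulo $r$ contains at least $\sigma L/r$ large indices. The factors in this class have product at most $\exp(-\sigma L/(rb^8))\le Y^{-c}$. Let $\mathcal J$ be the set of the other indices, so that $|\mathcal J|\ge(1-\eps/2)L-1$. It suffices to show, for each of the $r$ possible sets $\mathcal J$, that
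\begin{equation}\label{eq:noloss}
\sum_{q\sim Q}\sum_{k\sim K}\frac1{qk}\sum_{h\bmod q}\ \sum_{l\bmod k}\ \prod_{j\in\mathcal J}U^+(\theta_j)\ll Y^{o(1)}.
\end{equation}
Take independent copies $d_j$ of the variable in Lemma~\ref{lem:majorant}, and put
$$
m=\sum_{j\in\mathcal J}d_jb^j,\qquad m^*=\sum_{j\in\mathcal J}d_jb^{L-1-j}.
$$
The product in~\eqref{eq:noloss} equals $\E\,\e(\alpha m+\beta m^*)$. By orthogonality, the left side of~\eqref{eq:noloss} is at most
$$
\E\,\bigl|\{(q,k):\ q\sim Q,\ k\sim K,\ q\mid m,\ k\mid b^{N-L}m^*\}\bigr|.
$$
If some $d_j$ is nonzero, then $0<|m|,|m^*|<b^L$, and the divisor bound shows that there are $\ll Y^{o(1)}$ such pairs. For large $b$, the probability that all $d_j$ vanish is at most $b^{-(1-\eps/2)|\mathcal J|}\ll1/Y$. This proves~\eqref{eq:noloss}.

\smallskip
\emph{Terms with fewer than $\sigma L$ large indices.} By~\eqref{eq:elim}, we have $\|(b^2-1)b^j\alpha\|<b^{-2}$ for all but at most $2\sigma L$ of the indices $j\le L-2$. For each such index, the digits in places $j+1$ and $j+2$ of the fractional part of $(b^2-1)\alpha$ are equal. There are thus at most $2^Lb^{2\sigma L+1}$ possibilities for its first $L$ digits.

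If $b^\sigma\ge2$, it follows that $\alpha$ lies in a fixed union of $O(b^{3\sigma L})$ arcs of length $b^{-L}$. The same holds for $\beta$. One arc accounts for $O(1+Q^2b^{-L})$ reduced fractions $h/q$. For a given $k$, one arc accounts for $O(\gcd(k,b^N))$ residues $l$. Moreover
$$
\sum_{k\sim K}\frac{\gcd(k,b^N)}k\le2\,|\{d<2K:\ d\mid b^\infty\}|\ll Y^{o(1)}.
$$
Since $Y^{1/2}\le Q\le Y$, these terms contribute
$$
\ll b^{6\sigma L}\bigl(Q^{-1}+Qb^{-L}\bigr)Y^{o(1)}\ll b^{-\eps L/2}Y^{o(1)}\ll Y^{-\eps/3}.
$$
This proves Lemma~\ref{lem:medium}.\qed

\section{Study of horocycle arcs}\label{sec:horo}

We give $X$ the metric induced by a right invariant Riemannian metric on $\SL_2(\R)$. A ball of radius $\varrho\le1$ has measure $O(\varrho^3)$. Left multiplication by $\sg$ expands distances by a factor $O(\|\sg\|^2)$. Let $\Omega$ be the compact set of lattices of height at most $6$.

\subsection{Effective equidistribution}

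The following is~\cite[Theorem~1.1]{LMW} for the lattice $\SL_2(\Z)\times\SL_2(\Z)$ and base points in $\Omega^2$.

\begin{theorem}[Lindenstrauss, Mohammadi and Wang]\label{thm:LMW}
There are positive constants $A_0,\kappa_0,R_0$ and a Sobolev norm $\mathcal S$ such that, for $R\ge R_0$, $T\ge R^{A_0}$ and $\Lambda_1,\Lambda_2\in\Omega$, at least one of the following holds.
\begin{enumerate}
\item[(i)] For every $\Phi\in C_c^\infty(X^2)$, the quantity
\begin{equation}\label{eq:disc}
\Bigl|\int_0^1\Phi\bigl(\sa(T)\su(r)\Lambda_1,\sa(T)\su(r)\Lambda_2\bigr)\,dr-\int_{X^2}\Phi\,d\mu\,d\mu\Bigr|
\end{equation}
is at most $\mathcal S(\Phi)R^{-\kappa_0}$.
\item[(ii)] The point $(\Lambda_1,\Lambda_2)$ is within $(R\log T)^{A_0}/T$ of a periodic orbit of the diagonal copy of $\SL_2(\R)$ of volume at most $R$.
\end{enumerate}
\end{theorem}

We now fix $\ell$ so large that $\mathcal S(\Phi)\ll\cN(\Phi)$.

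\begin{lemma}\label{lem:LMW}
There is an absolute constant $A\ge1$ with the following property. Let $Y\ge A$, $Y^A\le T\le\exp Y$ and $\Lambda_1,\Lambda_2\in\Omega$. Suppose that~\eqref{eq:disc} is at least $1/Y$ for some smooth $\Phi$ with $\cN(\Phi)\le Y$. Then there are a positive integer $m\le Y^A$ and $\sg\in\SL_2(\R)$ such that
$$
\|\sg-1\|\le Y^A/T\qquad\text{and}\qquad\sqrt m\,\sg\Lambda_2\subseteq\Lambda_1 .
$$
\end{lemma}

\begin{proof}
By means of cutoff functions with uniformly bounded derivatives, (i) extends to all smooth $\Phi$ with $\cN(\Phi)<\infty$, with the bound $O(\cN(\Phi)R^{-\kappa_0})$. So (i) fails for $R=Y^{3/\kappa_0}$, and (ii) holds.

The orbit of $(\sg_1\Z^2,\sg_2\Z^2)$ is periodic exactly when $\sg_1^{-1}\sg_2$ commensurates $\SL_2(\Z)$. This means that $\sqrt m\,\sg_1^{-1}\sg_2$ is a primitive integer matrix for some integer $m\ge1$, and then $\sqrt m\,\sg_2\Z^2\subseteq\sg_1\Z^2$. The volume of the orbit is proportional to $[\SL_2(\Z):\Gamma_0(m)]\ge m$, so $m\ll R$. The lemma follows if $A$ is large enough.
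\end{proof}

\subsection{Shifts of the closed horocycle}

\begin{lemma}\label{lem:shift}
Let $Y$ be sufficiently large, $Y^{2A}\le T\le\exp Y$ and $w\in\R$. Suppose that $\cN(\Phi)\le Y$ and
$$
\Bigl|\int_0^1\Phi\bigl(\Lambda(\theta,T),\Lambda(\theta+w,T)\bigr)\,d\theta-\int_{X^2}\Phi\,d\mu\,d\mu\Bigr|\ge\frac1Y .
$$
Then $\|w-\omega\|\ll Y^A/T$ for some $\omega\in\cQ(Y^A)$.
\end{lemma}

\begin{proof}
We may assume that $|w|\le1$. Apply Lemma~\ref{lem:LMW} with $\Lambda_1=\Z^2$ and $\Lambda_2=\su(w)\Z^2$. The matrix $\sqrt m\,\sg\su(w)$ has integer entries, and its first row is $\sqrt m\,\bigl((1,w)+O(Y^A/T)\bigr)$. Take for $\omega$ the second entry of this row divided by the first.
\end{proof}

\subsection{Arcs that correlate with a given function}

\begin{lemma}\label{lem:few}
Let $Y$ be sufficiently large and $Y^{40A}\le B\le\exp Y$. Suppose that $\cN(\Psi)\le Y$ and $\int\Psi\,d\mu=0$, and let $p\in L^2[0,1]$ satisfy $\|p\|_2\le Y$. Then the set of $\Lambda\in X$ with
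\begin{equation}\label{eq:corr}
\hgt(\Lambda)\le Y\qquad\text{and}\qquad\Bigl|\int_0^1\Psi\bigl(\sa(B)\su(r)\Lambda\bigr)p(r)\,dr\Bigr|\ge\frac1Y
\end{equation}
can be covered by $Y^C$ balls of radius $Y^C/B$.
\end{lemma}

\begin{proof}
We first move the base point into $\Omega$. Let $\Lambda$ satisfy~\eqref{eq:corr}. Call $r\in[0,1)$ \emph{bad} if $\sa(t)\su(r)\Lambda$ has a nonzero vector shorter than $1/2$ for every $t\in[1,Y^{16}]$.

Up to sign, a unimodular lattice has at most one primitive vector shorter than $1$. By connectedness, for a bad $r$ the same primitive vector $v=(v_1,v_2)\in\Lambda$ serves for all $t$. Taking $t=1$ gives $|v|<1$, so $\pm v$ does not depend on $r$. Taking $t=Y^{16}$ gives $|v_1+rv_2|\le Y^{-8}$. Since $|v|\ge1/Y$, this forces $|v_2|\ge1/(3Y)$. The bad $r$ therefore have measure at most $6Y^{-7}$. By the Cauchy--Schwarz inequality, any set of them contributes at most $1/(2Y)$ to the integral in~\eqref{eq:corr}.

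For a dyadic interval $I=[s,s+1/T)\subseteq[0,1)$ with $T\le Y^{16}$, put
$$
\Lambda_I=\sa(T)\su(s)\Lambda,\qquad p_I(r)=p(s+r/T).
$$
Then $\|p_I\|_2\le Y^9$. If $r$ is not bad, choose $t$ for which the defining condition fails, and $I\ni r$ with $T\le t<2T$. Then $\Lambda_I\in\Omega$. The maximal intervals $I$ with $\Lambda_I\in\Omega$ are thus disjoint and cover all $r$ that are not bad. One of them contributes at least $|I|/(2Y)$ in absolute value. After a change of variable, this says that
\begin{equation}\label{eq:corrI}
\Lambda_I\in\Omega\qquad\text{and}\qquad\Bigl|\int_0^1\Psi\bigl(\sa(B/T)\su(r)\Lambda_I\bigr)p_I(r)\,dr\Bigr|\ge\frac1{2Y}.
\end{equation}
There are at most $2Y^{16}$ intervals $I$, and the map $\Lambda_I\mapsto\Lambda$ expands distances by $O(Y^{16})$. So we may fix $I$ and cover the set $E$ of the lattices $\Lambda_I$ that satisfy~\eqref{eq:corrI}.

For $\Lambda'\in E$ put $\chi_{\Lambda'}(r)=\Psi(\sa(B/T)\su(r)\Lambda')$. Suppose that the functions attached to $\Lambda_1,\dots,\Lambda_J\in E$ have pairwise inner products of modulus at most $Y^{-21}$. The Cauchy--Schwarz inequality gives
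$$
\Bigl(\frac J{2Y}\Bigr)^2\le Y^{18}\bigl(JY^2+J^2Y^{-21}\bigr),
$$
so that $J\le8Y^{22}$. Take a maximal such family.

Every other $\Lambda'\in E$ satisfies $|\langle\chi_{\Lambda_i},\chi_{\Lambda'}\rangle|>Y^{-21}$ for some $i$. We apply Lemma~\ref{lem:LMW} to $\Phi=\Psi\otimes\overline\Psi$, which has mean zero, with $Y^{21}$ and $B/T$ in place of $Y$ and $T$. It shows that $\Lambda'$ is within $Y^C/B$ of $m^{-1/2}$ times a sublattice of $\Lambda_i$ of index $m\le Y^C$. There are at most $m^2$ sublattices of index $m$, and the result follows.
\end{proof}

\section{Preliminary study of a large correlation}\label{sec:large}

\begin{defin}
Two elements $\omega,\nu\in\R/\Z$ are \emph{$t$-linked} if
$$
\|\omega b^j+\nu b^{N-1-j}\|\le t/b
$$
for all integers $j$ with $\min\{j,N-1-j\}\ge N/4$.
\end{defin}

This relation is symmetric. It is also additive: if $\omega,\nu$ are $t$-linked and $\omega',\nu'$ are $t'$-linked, then $\omega\pm\omega'$ and $\nu\pm\nu'$ are $(t+t')$-linked.

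\begin{lemma}\label{lem:transfer}
There is an absolute integer $C_1\ge1$ with the following property. Let $0<\eta<1$ and $3+\log b\le b^\eta$. Let $N$ be sufficiently large in terms of $b$ and $\eta$, and put $Z=x^\eta$. Suppose that $f$ and $g$ are $Z$-automorphic and that
$$
\Sigma=\sum_{0\le n<x}f(n)g\bigl(R_N(n)\bigr)\qquad\text{satisfies}\qquad|\Sigma|>x/Z .
$$
Then, for $Z\le H\le x^{1/C_1}$, the set $\cQ(H)$ can be partitioned into at most $Z^6$ classes so that the difference of any two elements of one class is $4$-linked to an element of $\cQ(H^{C_1})$.
\end{lemma}

\begin{proof}
Let $B=b^J$ satisfy $H^{C_2}\le B<bH^{C_2}$, and put $M=N-J$ and $y=b^M$. We choose the absolute constant $C_2$ in Step~4, and then take $C_1$ large in terms of $C_2$. The constants $C$ below depend on neither of them, nor on $\eta$. We may assume that $b\le Z$.

\smallskip
\emph{Step 1: matching the frequencies.} Write $n=n'+yt$ with $0\le n'<y$ and $0\le t<B$. Then $R_N(n)=R_J(t)+BR_M(n')$. Put $\Lambda_\alpha=\Lambda(\alpha,y)$ and
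$$
G_\beta(k)=\Psi_g\Bigl(\Lambda\Bigl(\frac{\beta+k}B,x\Bigr)\Bigr)=\Psi_g\bigl(\sa(y)\su(\beta)\su(k)\sa(B)\Z^2\bigr).
$$
We represent $\T_M$ by points of $[0,1)$. Fourier inversion on $\R/\Z$ for $f$, and modulo $x$ for $g$, gives
\begin{align*}
f(n)&=\frac{\sqrt x}y\sum_{\alpha\in\T_M}\int_0^1\Psi_f\bigl(\sa(B)\su(r)\Lambda_\alpha\bigr)\e\Bigl(-n'\Bigl(\alpha+\frac ry\Bigr)-rt\Bigr)\,dr,\\
g\bigl(R_N(n)\bigr)&=\frac1{\sqrt x}\sum_{\beta\in\T_M}\ \sum_{k\bmod B}G_\beta(k)\e\Bigl(-R_M(n')\beta-R_J(t)\frac{\beta+k}B\Bigr).
\end{align*}
Therefore
\begin{equation}\label{eq:Sigma}
\Sigma=B\sum_{\alpha,\beta\in\T_M}\int_0^1\Psi_f\bigl(\sa(B)\su(r)\Lambda_\alpha\bigr)\,p_\beta(r)\,F_M\Bigl(-\alpha-\frac ry,-\beta\Bigr)\,dr,
\end{equation}
where
$$
p_\beta(r)=\frac1B\sum_{0\le t<B}\ \sum_{k\bmod B}G_\beta(k)\e\Bigl(-rt-R_J(t)\frac{\beta+k}B\Bigr).
$$
The function $p_\beta$ is defined for all real $\beta$ and has period $1$ in $\beta$. Since $R_J$ permutes $\{0,\dots,B-1\}$, Parseval's identity gives
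\begin{equation}\label{eq:p}
\|p_\beta\|_2\le Z,\qquad
\|p_\beta-p_{\beta'}\|_2\le\max_k|G_\beta(k)-G_{\beta'}(k)|+2\pi Z|\beta-\beta'| .
\end{equation}

For $0\le n'<y$ and $0\le r\le1$ we have the finite Fourier expansion
$$
\e(-rn'/y)=\sum_{\xi\in\T_M}\kappa_\xi(r)\e(-\xi n'),\qquad \kappa_\xi(r)\ll\frac1{1+y\|\xi\|}.
$$
We insert it in~\eqref{eq:Sigma}. This yields $\xi\in\T_M$ and a function $\kappa$ with $|\kappa|\le1$ such that
$$
\sum_{\alpha,\beta\in\T_M}|F_M(\alpha+\xi,\beta)|\,|I(\alpha,\beta)|\gg\frac y{Z\log x},
$$
where
$$
I(\alpha,\beta)=\int_0^1\Psi_f\bigl(\sa(B)\su(r)\Lambda_\alpha\bigr)\kappa(r)p_\beta(r)\,dr .
$$
As $(3+\log b)^M\le Z$, Lemma~\ref{lem:cells}(ii) provides a cell such that the sum of $|I(\alpha,\beta)|$ over $(\alpha+\xi,\beta)$ in this cell is at least $4y/Z^3$. The cell has at most $y$ points, and $|I|\le Z^2$. Hence at least $3y/Z^5$ of its points satisfy $|I|\ge Z^{-3}$.

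Next, at most $3y/Z^6$ elements $\alpha=a/y$ of $\T_M$ have $\hgt(\Lambda_\alpha)>Z^3$. Indeed, for such $\alpha$ there is $1\le q<\sqrt y/Z^3$ such that $qa$ is within $\sqrt y/Z^3$ of a multiple of $y$. Each $q$ accounts for at most $2\sqrt y/Z^3+\gcd(q,y)\le3\sqrt y/Z^3$ values of $a$.

By Lemma~\ref{lem:cells}(i), we obtain a set $\cB\subseteq\T_M$ with $|\cB|\ge y/Z^5$ and an injective map $\beta\mapsto\alpha(\beta)$ on $\cB$. All the points $(\alpha(\beta)+\xi,\beta)$ lie in one cell, and
\begin{equation}\label{eq:good}
|I(\alpha(\beta),\beta)|\ge Z^{-3},\qquad\hgt(\Lambda_{\alpha(\beta)})\le Z^3,\qquad\hgt(\Lambda_\beta)\le Z^3\qquad(\beta\in\cB).
\end{equation}

\smallskip
\emph{Step 2: the partition.} For $\nu\in\cQ(H)$ let $v(\nu)$ be a point of $\T_M$ nearest to $B\nu$, and put $\cB_\nu=\cB-v(\nu)$. Choose a maximal set $\cV\subseteq\cQ(H)$ such that $|\cB_\nu\cap\cB_{\nu'}|\le y/(2Z^{10})$ for distinct $\nu,\nu'\in\cV$. By the Cauchy--Schwarz inequality,
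$$
|\cV|^2|\cB|^2\le y\Bigl(|\cV||\cB|+\frac{|\cV|^2y}{2Z^{10}}\Bigr),
$$
whence $|\cV|\le2Z^5\le Z^6$. To each $\nu\in\cQ(H)$ we assign some $\nu_0\in\cV$ with $|\cB_\nu\cap\cB_{\nu_0}|>y/(2Z^{10})$. This defines the classes. By additivity, it suffices to show that $\nu-\nu_0$ is $2$-linked to an element of $\cQ(B^C)$.

Fix $\nu$, and represent $v(\nu)-v(\nu_0)$ by a real number
\begin{equation}\label{eq:v}
v=\rho+\sigma/y,\qquad\rho\equiv B(\nu-\nu_0)\bmod1,\qquad|\sigma|\le1 .
\end{equation}
The denominator $d$ of $\rho$ is at most $H^2$. More than $y/(2Z^{10})$ elements $\beta\in\cB$ satisfy $\beta+v\in\cB$. By Lemma~\ref{lem:cells}(iii), the difference $\alpha(\beta+v)-\alpha(\beta)$ takes at most $2^M\le Z$ values. It therefore takes a single value $w$ on a set $\cB'$ with $|\cB'|\ge y/(2Z^{11})$. The pair $(w,v)$ satisfies~\eqref{eq:diff}.

\smallskip
\emph{Step 3: counting the pairs $(p_\beta,p_{\beta+v})$.} Let $\beta\in\cB'$. A reduced basis of $\Lambda_\beta$ gives a factorisation
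$$
\sa(y)\su(\beta)=\sg_\beta\gamma_\beta,\qquad\gamma_\beta\in\SL_2(\Z),\qquad\|\sg_\beta\|\ll Z^3 .
$$
Then
\begin{align*}
G_\beta(k)&=\Psi_g\bigl(\sg_\beta\,\gamma_\beta\su(k)\sa(B)\Z^2\bigr),\\
G_{\beta+v}(k)&=\Psi_g\bigl(\su(\sigma)\sg_\beta\,\gamma_\beta\su(\rho+k)\sa(B)\Z^2\bigr).
\end{align*}
The lattice $d\sqrt B\,\su(\rho+k)\sa(B)\Z^2$ is spanned by $(dB,0)$ and $(d\rho+dk,d)$. It has index $d^2B$ in $\Z^2$, so it contains $d^2B\Z^2$. Its image under $\gamma_\beta$ thus depends only on $\gamma_\beta$ modulo $d^2B$. The same is true with $0$ in place of $\rho$.

We sort the elements of $\cB'$ into \emph{types}. A type specifies $\gamma_\beta$ modulo $d^2B$, and it specifies $\beta$ and the entries of $\sg_\beta$ to within $Z^{-20}$. Since $|\SL_2(\Z/m\Z)|\le m^3$, there are at most $B^3H^C$ types. If $\beta$ and $\beta_1$ have the same type, then $\sg_\beta\sg_{\beta_1}^{-1}=1+O(Z^{-17})$. By~\eqref{eq:p} and the bound $\cN(\Psi_g)\le Z$, it follows that
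$$
\|p_\beta-p_{\beta_1}\|_2+\|p_{\beta+v}-p_{\beta_1+v}\|_2\ll Z^{-16}.
$$
Together with~\eqref{eq:good}, this gives
$$
|I(\alpha(\beta),\beta_1)|\ge Z^{-4}\qquad\text{and}\qquad|I(\alpha(\beta)+w,\beta_1+v)|\ge Z^{-4}.
$$
We fix one $\beta_1$ of each type and apply Lemma~\ref{lem:few}, with $Y=Z^4$, to $\kappa p_{\beta_1}$ and to $\kappa p_{\beta_1+v}$. This is allowed if $C_2\ge160A$. We conclude that the points
\begin{equation}\label{eq:points}
\bigl(\Lambda_{\alpha(\beta)},\Lambda_{\alpha(\beta)+w}\bigr),\qquad\beta\in\cB',
\end{equation}
lie in a union of $B^3H^C$ balls of radius $Z^C/B$ in $X^2$.

\smallskip
\emph{Step 4: the shift $w$ is nearly rational.} The space $X^2$ has dimension $6$, so this union is very small. Let $\cU$ be the set of the points $(\Lambda_\theta,\Lambda_{\theta+w})$ with $0\le\theta-\alpha(\beta)\le1/(By)$ for some $\beta\in\cB'$. Each of them is within $O(1/B)$ of a point~\eqref{eq:points}, and so has height $O(Z^3)$.

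Convolve the indicator function of the $(1/B)$-neighbourhood of $\cU$ with a smooth probability density supported in the ball of radius $1/B$ in $\SL_2(\R)^2$. We obtain a smooth function $\Phi\ge0$, equal to $1$ on $\cU$, with
$$
\cN(\Phi)\le B^C,\qquad\int_{X^2}\Phi\,d\mu\,d\mu\le B^3H^C\cdot B^{-6}.
$$
Since $\beta\mapsto\alpha(\beta)$ is injective, we also have
$$
\int_0^1\Phi(\Lambda_\theta,\Lambda_{\theta+w})\,d\theta\ge\frac{|\cB'|}{By}\ge\frac1{2Z^{11}B}.
$$
We choose $C_2\ge160A$ so large that the first integral is at most $B^{-2}$ and the second is at least $2B^{-2}$. If $C_1$ is large enough, Lemma~\ref{lem:shift} applies with $T=y$ and $Y=B^C$. It gives $\omega\in\cQ(B^C)$ with $\|w-\omega\|\le B^C/y$.

Finally, let $\min\{j,N-1-j\}\ge N/4$. For large $C_1$ we have $B^{C+1}\le x^{1/8}$, and in particular $j<M$. By~\eqref{eq:diff} and~\eqref{eq:v},
$$
\|\omega b^j+(\nu-\nu_0)b^{N-1-j}\|\le\frac1b+\frac{b^jB^C}y+\frac{b^{M-1-j}}y\le\frac1b+2x^{-1/8}\le\frac2b .
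$$
Thus $\omega$ and $\nu-\nu_0$ are $2$-linked, as required.
\end{proof}

\section{Proof of Lemma~\ref{lem:critical}}\label{sec:proofcrit}

We show that the conclusion of Lemma~\ref{lem:transfer} cannot hold. With $Z=x^\eta$, put
$$
s=24C_1^2,\qquad t=\lceil b^{1/s}\rceil,\qquad P_0=Z^{6(s+3)},\qquad H_0=(2P_0)^{3C_1^2}.
$$
We fix the absolute constant $\eta$ so small that $H_0^2\le x^{1/4}$ for large $N$. We then take $b$ so large that $3+\log b\le b^\eta$ and $25t\le b^{2/s}$, and $N$ so large that $P_0>b^2$.

\subsection{Choice of an auxiliary prime}

Call $\sigma\in\cQ(H_0)$ \emph{exceptional} if
$$
\|\sigma b^j\|\le12t/b\qquad(N/3\le j\le2N/3).
$$
We claim that some prime $P\in[P_0,2P_0]$ divides the denominator of no exceptional element.

Let $L$ be the least integer with $b^L\ge H_0^2$, so that $L\le N/4+1$. For exceptional $\sigma$ put $\sigma'=\sigma b^{\lceil N/3\rceil}$. The denominators of $\sigma$ and $\sigma'$ have the same prime factors in $[P_0,2P_0]$. Each of the first $L$ digits of $\sigma'$ is at most $12t$ or at least $b-12t$. These digits determine $\sigma'$, because distinct elements of $\cQ(H_0)$ are at least $H_0^{-2}$ apart. The number of possible $\sigma'$ is therefore at most
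$$
(25t)^L\le(bH_0^2)^{2/s}\ll P_0^{1/2}.
$$
Each denominator has $O(1)$ prime factors in $[P_0,2P_0]$, and the claim follows from Chebyshev's estimate. We fix such a prime $P$.

\subsection{The contradiction}

Suppose that Lemma~\ref{lem:critical} fails. Then Lemma~\ref{lem:transfer} applies both with $H=P$ and with $H=P^{C_1}$.

One class of $\cQ(P)$ contains the fractions $a/P$ for at least $P/Z^6\ge Z^{6(s+2)}$ residues $a$ modulo $P$. Fix one such residue $a_0$. For each of these residues $a$, choose $\omega_a\in\cQ(P^{C_1})$ that is $4$-linked to $(a-a_0)/P$.

We reach the multiplier $b$ in small steps. Put $m_i=\lfloor b/t^i\rfloor$, so that $m_0=b$ and $m_{s+1}=0$. Then
$$
m_i=tm_{i+1}+d_i,\qquad0\le d_i<t,\qquad b=\sum_{i=0}^sd_it^i .
$$
To each $a$ we attach the list of the classes of $m_0\omega_a,\dots,m_s\omega_a$ in $\cQ(P^{C_1})$. There are at most $Z^{6(s+1)}$ lists, so two distinct residues $a$ and $a'$ have the same list. Put
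$$
\omega=\omega_a-\omega_{a'},\qquad\nu=\frac{a-a'}P .
$$
Then $\omega$ and $\nu$ are $8$-linked. For $0\le i\le s$, the element $m_i\omega$ is $4$-linked to some $\nu_i\in\cQ(P^{C_1^2})$. We put $\nu_{s+1}=0$.

Since $(m_i-tm_{i+1}-d_i)\omega=0$, additivity shows that
$$
\sigma_i=\nu_i-t\nu_{i+1}-d_i\nu\qquad(0\le i\le s)
$$
is $12t$-linked to $0$. It belongs to $\cQ(H_0)$, so it is exceptional.

Next, compare the link between $b\omega$ and $\nu_0$ at the index $j-1$ with the link between $\omega$ and $\nu$ at the index $j$:
$$
\|\omega b^j+b\nu_0\,b^{N-1-j}\|\le4/b,\qquad\|\omega b^j+\nu b^{N-1-j}\|\le8/b .
$$
Both hold when $\min\{j,N-1-j\}\ge N/4+1$. Hence $\sigma=b\nu_0-\nu$ is exceptional too.

Now $\sum_{i=0}^st^i\sigma_i=\nu_0-b\nu$, and so
$$
(b^2-1)\nu=\sigma-b\sum_{i=0}^st^i\sigma_i\qquad\text{in }\Q/\Z .
$$
The denominator of the right side is prime to $P$. The denominator of the left side equals $P$, because $P>b^2$. This contradiction proves Lemma~\ref{lem:critical}.\qed

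\section{Proofs of main results}

We may assume that $N$ is large. We put $Q_0=\exp(c_0\sqrt N)$, where $c_0>0$ is sufficiently small in terms of $b$.

\subsection{Proof of Theorem~\ref{thm:level}}

We detect the two congruences by additive characters and write the frequencies as reduced fractions $h/q$ and $l/k$. Summing over the multiples $m_1$ of $q$ and $m_2$ of $k$, we bound the sum in the theorem by
$$
\ll xN^2\sum_{\substack{1<qk\le x^{1-\eps}\\\gcd(qk,b^3-b)=1}}\frac1{qk}\sums_{h\bmod q}\ \sums_{l\bmod k}\Bigl|F_N\Bigl(\frac hq,\frac lk\Bigr)\Bigr|.
$$
In each term, $q$ or $k$ lies outside $\cD$. By Lemma~\ref{lem:individual}, the terms with $qk\le Q_0$ contribute $O(xN^2Q_0^2\exp(-cN/\log 2Q_0))$. By Lemma~\ref{lem:medium}, the others contribute $O(xN^4Q_0^{-c})$. Both bounds are $O(x\exp(-c\sqrt N))$.\qed

\subsection{Proof of Theorem~\ref{thm:cusp}}\label{sec:cusp}

For a large parameter $\Delta$, choose smooth functions $w_1,w_2:\R\to[0,1]$ with $w_i^{(j)}\ll_j\Delta^j$ as follows. The function $w_1$ is supported in $[1/b,1]$ and equals $1$ on $[1/b+1/\Delta,1-1/\Delta]$. The function $w_2$ is supported in $[1/\Delta,1]$ and equals $1$ on $[2/\Delta,1-1/\Delta]$. Since $R_N$ is a bijection, inserting the weight
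\begin{equation}\label{eq:weight}
w_1(n/x)\,w_2(R_N(n)/x)
\end{equation}
in a sum over the $N$-digit integers changes only $O(1+x/\Delta)$ terms.

Let $\phi$ be one of the two cusp forms, with weight $k$, coefficients $\lambda(n)$ and cutoff $w$. Identify $\R^2$ with $\mathbb C$, and put $\widetilde\phi(\Z z_1+\Z z_2)=z_1^{-k}\phi(z_2/z_1)$ for $\operatorname{Im}(z_2/z_1)>0$. This function on $X$ and its derivatives decrease rapidly in the cusp. Its mean is zero, because rotations act on it by a nontrivial character. Also
$$
\sqrt x\,\widetilde\phi\bigl(\Lambda(\alpha,x)\bigr)=\sum_{n\ge1}\lambda(n)\Bigl(\frac nx\Bigr)^{(k-1)/2}\exp(-2\pi n/x)\e(n\alpha).
$$
Write $w(t)t^{(1-k)/2}\exp(2\pi t)=\int_\R V(r)\e(rt)\,dr$, and put
$$
\Psi(\Lambda)=\int_\R V(r)\,\widetilde\phi\bigl(\su(r)\Lambda\bigr)\,dr .
$$
Since $\su(r)\Lambda(\alpha,x)=\Lambda(\alpha+r/x,x)$, we have
$$
\sum_n\lambda(n)w(n/x)\e(n\alpha)=\sqrt x\,\Psi\bigl(\Lambda(\alpha,x)\bigr).
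$$
The function $\Psi$ has mean zero, and
$$
\cN(\Psi)\ll\int_\R|V(r)|(1+|r|)^C\,dr\ll\Delta^{C+k}.
$$
Take $\Delta=x^{2\delta}$, with $\delta$ small in terms of $k_1$ and $k_2$. Then both functions $\lambda_i(n)w_i(n/x)$ are $x^\eta$-automorphic. By Lemma~\ref{lem:critical} and Deligne's bound $\lambda_i(n)\ll\tau(n)$ from~\cite{Del}, the sum in the theorem is
$$
\ll x^{1-\eta}+x^{1-2\delta+o(1)}\ll x^{1-\delta}.
$$
This proves Theorem~\ref{thm:cusp}.\qed

\subsection{Proof of Theorem~\ref{thm:tau}}

We use a standard smooth form of the hyperbola identity. Fix a smooth nonincreasing function $\varpi$ on $(0,\infty)$, equal to $1$ on $(0,1/2]$, with $\varpi(t)+\varpi(1/t)=1$. Then $\tau(n)=2\sum_{m\mid n}\varpi(m/\sqrt n)$. As $m^{-1}\sum_{q\mid m}c_q(n)$ detects the condition $m\mid n$, we obtain
$$
\tau(n)=\sum_{q\ge1}\frac{c_q(n)}q\,W\Bigl(\frac q{\sqrt n}\Bigr),\qquad W(t)=2\sum_{m\ge1}\frac{\varpi(mt)}m .
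$$
The function $W$ is smooth and nonincreasing, and it vanishes for $t\ge2$. For $j\ge1$ we have $W^{(j)}(t)\ll_jt^{-j}$. The symmetry of $\varpi$ gives $\int_0^\infty\varpi'(u)\log u\,du=0$, so
\begin{equation}\label{eq:W}
W(t)=-2\int_0^\infty\varpi'(u)\sum_{m\le u/t}\frac1m\,du=-2\log t+2\gamma_0+O(t)\qquad(t\le2).
\end{equation}
Thus $S(N)=\sum_{q,k\ge1}S_{q,k}$, where
$$
S_{q,k}=\frac1{qk}\sum_{x/b\le n<x}c_q(n)\,c_k(\mirror n)\,W\Bigl(\frac q{\sqrt n}\Bigr)W\Bigl(\frac k{\sqrt{\mirror n}}\Bigr).
$$

Let $\eps>0$ be a small absolute constant, chosen below. Take a smooth function $\chi\ge0$, supported in $[1/2,2]$, with $\sum_Q\chi(q/Q)=1$ for $q\ge1$, where $Q$ runs over the powers of $2$. We insert this partition of unity in both $q$ and $k$, and call a box $(Q,K)$ \emph{large} if $QK\ge x^{1-\eps}/4$. The other boxes together give $S_{q,k}$ a weight in $[0,1]$. This weight is $1$ if $qk\le Q_0$ and $0$ if $qk\ge x^{1-\eps}$.

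\subsubsection{Large moduli}

A large box contributes only if $Q,K\le4\sqrt x$, and then $Q,K\ge x^{1/2-\eps}/16$. Its contribution is $\sum_nf_Q(n)f_K(\mirror n)$, where
$$
f_Q(n)=\sum_q\chi\Bigl(\frac qQ\Bigr)\frac{c_q(n)}qW\Bigl(\frac q{\sqrt n}\Bigr).
$$
From $|c_q(n)|\le\sum_{d\mid\gcd(q,n)}d$ we get $f_Q(n)\ll\tau(n)\log x$. We may therefore insert the weight~\eqref{eq:weight}, with $\Delta=x^\eps$, at the cost of $O(x^{1-\eps+o(1)})$.

Let $w$ be $w_1$ or $w_2$. We show that $f(n)=w(n/x)f_Q(n)$ is $x^\eta$-automorphic. We have
$$
f(n)=\frac1{\sqrt x}\sum_{q\ge1}c_q(n)V\Bigl(\frac q{\sqrt x},\frac nx\Bigr),\qquad
V(s,t)=\frac{w(t)}s\,\chi\Bigl(\frac{s\sqrt x}Q\Bigr)W\Bigl(\frac s{\sqrt t}\Bigr).
$$
The function $V$ is supported in $[1/(32\Delta),2]\times[1/\Delta,1]$, and its derivatives of order $j$ are $O_j(\Delta^{C(j+1)})$. Poisson summation in $n$ gives
$$
\sum_nf(n)\e(n\alpha)=\sqrt x\sum_{q\ge1}\ \sum_{\substack{h\in\Z\\\gcd(h,q)=1}}\psi\Bigl(\sqrt x\,(h+q\alpha),\frac q{\sqrt x}\Bigr),
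$$
where
$$
\psi(v_1,v_2)=\int_\R V(v_2,t)\e(tv_1/v_2)\,dt
$$
for $v_2>0$, and $\psi=0$ otherwise. The right side equals $\sqrt x\,\Psi(\Lambda(\alpha,x))$, where $\Psi(\Lambda)$ is the sum of $\psi$ over the primitive vectors of $\Lambda$. By Siegel's mean value theorem~\cite{Sie} and Fourier inversion,
$$
\int_X\Psi\,d\mu=\frac1{\zeta(2)}\int_{\R^2}\psi=\frac1{\zeta(2)}\int_0^\infty sV(s,0)\,ds=0 .
$$

It remains to bound $\cN(\Psi)$. The Lie algebra acts on $\psi$ by linear vector fields. For a monomial $D$ of degree at most $\ell$, integration by parts gives
$$
D\psi(v)\ll\Delta^C(1+|v|)^{-\ell-5}.
$$
A lattice of height $H$ has $O((1+H\varrho)^2)$ points of length at most $\varrho$. This gives $H^\ell D\Psi\ll\Delta^C$ when $H\le32\Delta$. When $H>32\Delta$, the two shortest vectors lie outside the support of $\psi$, and all other primitive vectors have length at least $H$. The same bound follows.

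Hence $\cN(\Psi)\ll\Delta^C$, and we fix $\eps\le\min\{1/4,\eta/(2C)\}$. By Lemma~\ref{lem:critical}, the $O(N^2)$ large boxes contribute $O(x^{1-c})$ in total.

\subsubsection{Intermediate moduli}

Consider $W(q/\sqrt n)$ restricted to $x/b\le n<x$, and $W(k/\sqrt n)$ restricted to $1\le n<x$. Each is monotonic on its interval and is $O(N)$. By partial summation, each has the form $\int_0^1\kappa(\xi)\e(n\xi)\,d\xi$ with
$$
\kappa(\xi)\ll N\min\{x,\|\xi\|^{-1}\},
$$
uniformly in $q$ and $k$. This majorant has integral $O(N^2)$. Since Lemma~\ref{lem:medium} is uniform in $\xi$ and $\xi'$, a dyadic decomposition gives
$$
\sum_{Q_0<qk\le x^{1-\eps}}|S_{q,k}|\ll xN^6Q_0^{-c}\ll x\exp(-c\sqrt N).
$$

\subsubsection{Small moduli}

Let $qk\le Q_0$. Put $I=\lfloor N/3\rfloor$ and $L=N-2I$, and write
$$
n=n_0+b^In_1+b^{I+L}R_I(n_2),\qquad\mirror n=n_2+b^IR_L(n_1)+b^{I+L}R_I(n_0),
$$
with $0\le n_0,n_2<b^I$ and $0\le n_1<b^L$. The condition $n\ge x/b$ becomes $b\nmid n_2$. Put
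$$
z(m)=\frac{R_I(m)+1}{b^I},\qquad\cL(z,q)=\log x+\log z+2\gamma_0-2\log q .
$$
All but at most $x^{5/6}$ values of $n$ satisfy $\mirror n\ge x^{5/6}$. For these, by~\eqref{eq:W}, the two factors $W$ in $S_{q,k}$ equal $\cL(z(n_2),q)$ and $\cL(z(n_0),k)$ up to $O(x^{-1/6})$. Hence
$$
S_{q,k}=\frac1{qk}\sum_{n_0}\sum_{b\nmid n_2}\cL(z(n_2),q)\,\cL(z(n_0),k)\sum_{n_1}c_q(n)c_k(\mirror n)+O(x^{6/7}).
$$
If $q$ or $k$ lies outside $\cD$, we open the Ramanujan sums and apply Lemma~\ref{lem:individual} to the sum over $n_1$. All such pairs together contribute
$$
\ll Q_0^2\bigl(xN^2\exp(-cN/\log 2Q_0)+x^{6/7}\bigr)\ll x\exp(-c\sqrt N).
$$

Now let $q,k\in\cD$. Write $q=q_1q_2$ and $k=k_1k_2$, with $q_1,k_1\mid b^\infty$ and $q_2,k_2\mid b^2-1$. As $Q_0\le2^I$, both $q_1$ and $k_1$ divide $b^I$. By multiplicativity and~\eqref{eq:congr},
$$
c_q(n)c_k(\mirror n)=c_{q_1}(n_0)\,c_{k_1}(n_2)\,c_{q_2}(n)\,c_{k_2}(n).
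$$
By orthogonality, the sum of $c_{q_2}(n)c_{k_2}(n)$ over $n_1$ is $b^L\varphi(q_2)\mathbf 1_{q_2=k_2}+O(1)$.

To remove the dependence on $I$, take independent uniform digits $d_0,d_1,\dots$. Consider the $b$-adic integer $\mathfrak n=\sum d_jb^j$ and the real number $\mathfrak z=\sum d_jb^{-j-1}$, which is uniform on $[0,1]$. We have
$$
\E\,\bigl|\log z(\mathfrak n\bmod b^I)-\log\mathfrak z\bigr|\ll Nb^{-I}.
$$
Therefore $S_{q,k}=x\,\Pi_{q,k}(\log x)+O(x^{6/7})$, where
\begin{equation}\label{eq:Pi}
\Pi_{q,k}(\log x)=\mathbf 1_{q_2=k_2}\frac{\varphi(q_2)}{qk}\,
\E\bigl[c_{q_1}(\mathfrak n)\cL(\mathfrak z,k)\bigr]\,
\E\bigl[\mathbf 1_{d_0\ne0}\,c_{k_1}(\mathfrak n)\cL(\mathfrak z,q)\bigr].
\end{equation}
This is a polynomial in $\log x$ of degree at most $2$, with coefficients independent of $N$.

Since $\E\,c_{q_1}(\mathfrak n)^2=\varphi(q_1)$, the Cauchy--Schwarz inequality shows that these coefficients are $O((qk)^{-1/3})$. The series $\sum_{q\in\cD}q^{-1/6}$ converges. So does
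$$
\Pi_b=\sum_{q,k\in\cD}\Pi_{q,k},
$$
and its terms with $qk>Q_0$ contribute $O(N^2Q_0^{-1/6})$ to $\Pi_b(\log x)$. Combining the three ranges of moduli, we obtain the asymptotic formula.

Finally,
$$
\E\,c_{q_1}(\mathfrak n)=\mathbf 1_{q_1=1},\qquad
\E\bigl[\mathbf 1_{d_0\ne0}\,c_{k_1}(\mathfrak n)\bigr]=\mathbf 1_{k_1=1}-\frac{\varphi(k_1)}b\mathbf 1_{k_1\mid b}.
$$
Summing the leading coefficients of~\eqref{eq:Pi} gives the value stated in the theorem. It is positive because $\sum_{k\mid b}\varphi(k)/k<\sum_{k\mid b}\varphi(k)=b$. This proves Theorem~\ref{thm:tau}.\qed

\end{document}
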